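\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\repname}{}
\newtheorem*{repinner}{\repname}
\newenvironment{repthm}[1]
 {\renewcommand{\repname}{Theorem \ref{#1}}\begin{repinner}}{\end{repinner}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\CH}{CH}
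\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{The Abel--Jacobi Image on Self-Products and on the Jacobian
of a Very General Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, with rational coefficients and in every codimension, the image of
the Abel--Jacobi map on the powers of a very general curve of genus $g\ge4$ and
of its Jacobian. Apart from the contribution of algebraically trivial cycles, it
comes from the Ceresa cycle. For one-cycles on the Jacobian we show moreover
that the integral image in the primitive intermediate Jacobian is infinite
cyclic. By a theorem of Nori the bound on the genus is optimal. The main step
is a classification of normal functions on arbitrary, possibly ramified, covers
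of the moduli space of curves. We reduce it, by a Fourier expansion around a
totally degenerate stable curve, to a calculation with cycles and cuts in the
dual graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective complex curve of genus $g$ with Jacobian $J$, and
let $X=C^n\times J^m$. For a Hodge structure $V$ of weight $-1$ we write
$\cJ(V)=V_\CC/(F^0+V_\Z)$ for its intermediate Jacobian. Integration over chains
defines the Abel--Jacobi map
\begin{equation}\label{eq-aj}
 \AJ\colon \CH^p(X)_{\hom}\longrightarrow \cJ\big(H^{2p-1}(X,\Z(p))\big)
\end{equation}
on homologically trivial cycles. Our subject is the image of this map for very
general $C$.

The basic case is that of one-cycles on $J$. Put $H=H_1(C,\Z)$, let
$\theta\in\Lambda^2H$ be the class of the curve, and set
$P=\Lambda^3H/(\theta\wedge H)$. The induced map
\begin{equation}\label{eq-prim}
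 \CH_1(J)_{\hom}\longrightarrow\cJ(P)
\end{equation}
factors through the Griffiths group. For $g\ge3$ the class $\nu_0(C)$ of the
cycle $C-(-1)_*C$ has infinite order, by Ceresa \cite{ceresa}. For $g=3$, Nori
\cite{nori} and Bardelli \cite{bardelli} transported the Ceresa cycles of
isogenous Jacobians to $J$, which gives an image of infinite rank. Shnidman and
Sweeting \cite{ss} have recently found abelian threefolds over $\Q$ whose
geometric Griffiths groups have infinite rank, using dual graphs of semistable
fibres.

For $g\ge4$ one may ask whether there is anything besides the Ceresa cycle. Hain
\cite{hain} proved that nothing else comes from families of cycles over the
moduli spaces of curves with a level structure. A cycle on a very general fibre,
however, is defined only over some finite cover of an open part of $\cM_g$. This
cover may be ramified, as it is for Nori's cycles. The infinitesimal method of
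Green \cite{green} and Voisin is insensitive to such covers. It shows that the
primitive image is torsion for a very general abelian variety of dimension at
least four (see \cite{fakh,kk}), whereas on Jacobians the infinitesimal invariant
of the Ceresa cycle does not vanish \cite{cp}. We prove:

\begin{repthm}{thm-int}
Let $C$ be a very general curve of genus $g\ge4$. Then the image of
\eqref{eq-prim} is an infinite cyclic group. In particular $\nu_0(C)$ generates
a subgroup of finite index in it.
\end{repthm}

With rational coefficients we can treat all products and all codimensions.
Decompose the cohomology into irreducible representations $V$ of $\Sp(H_\Q)$,
\begin{equation}\label{eq-dec}
 H^{2p-1}(X,\Q(p))=\bigoplus_V V\otimes M_V .
\end{equation}

\begin{repthm}{thm-rat}
Let $C$ be a very general curve of genus $g\ge4$. Then the image of
\eqref{eq-aj}, tensored with $\Q$, equals
\[
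 \big(\cJ(H)_\Q\otimes M_H\big)\ \oplus\ \big(\nu_0(C)\otimes M_P\big).
\]
The first summand is the image of the algebraically trivial cycles.
\end{repthm}

For one-cycles on $C^3$ the space $M_P$ is a line. Modulo algebraically trivial
cycles the rational image is therefore spanned by the modified diagonal of Gross
and Schoen \cite{gs}. Both theorems rest on the following extension of Hain's
result from level covers to all covers.

\begin{repthm}{thm-nf}
Let $g\ge4$, let $B$ be a smooth connected variety with a dominant generically
finite morphism to $\cM_g$, and let $V\ne H_\Q$ be an irreducible representation
of odd weight. Then every normal function $\nu$ on $B$ with values in $\cJ(V)$
is torsion, unless $V=P_\Q$. In that case $k\nu=l\nu_0$ for some integers $k>0$
and $l$.
\end{repthm}

We regard Griffiths transversality as a linear system of differential equations
for $\nu$. Its symbol turns out to be injective at every non-hyperelliptic curve.
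Hence solutions cannot ramify inside $\cM_g$, and they form a finite-dimensional
representation of the mapping class group. The symbol remains injective at a
suitable totally degenerate stable curve, where it depends only on the dual
graph. Through a Fourier expansion this forces the Dehn twists to act trivially
on $\nu$ modulo flat sections, and Johnson's theorem finishes the proof. The
hypothesis $g\ge4$ is visible in Lemma \ref{lem-four}.

Our results concern the image of the Abel--Jacobi map only. Its kernel on the
Griffiths group can be nonzero \cite{fakh}. We also do not compute the index in
Theorem \ref{thm-int}.

\section{Normal Functions}

Throughout we assume $g\ge4$. The mapping class group $\Mod_g$ acts on
Teichm\"uller space $\cT_g$ with quotient stack $\cM_g$. Let $V$ be an irreducible
algebraic representation of $\Sp(H_\Q)$ \emph{of odd weight}, that is, a summand
of an odd tensor power of $H_\Q$. After a Tate twist it defines a polarized
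variation of Hodge structure of weight $-1$ on $\cM_g$. We denote the associated
filtered flat bundle by $(\cV,\nabla,F)$ and fix a lattice $V_\Z$. For $V=P_\Q$
we take the lattice $P$.

\begin{defn}
A holomorphic section of $\cV/F^0$ is \emph{horizontal} if it is killed by
\[
 \nabla\colon \cV/F^0\longrightarrow\Omega^1\otimes\cV/F^{-1}.
\]
A \emph{normal function} is a holomorphic section of $\cJ(V)$ whose local lifts
to $\cV/F^0$ are horizontal. We write $S$ for the $\Mod_g$-module of horizontal
sections over $\cT_g$.
\end{defn}

\begin{ex}
Flat sections are horizontal. Since $V_\CC$ is irreducible and $F^0\neq\cV$, this
gives an inclusion $V_\CC\subseteq S$. By Griffiths, a family of homologically
trivial cycles defines a normal function \cite[Ch.~7]{voisin}. The Ceresa cycles
give a normal function $\nu_0$ on $\cM_g$ with values in $\cJ(P)$.
\end{ex}

A normal function on $\cM_g$ lifts to some $s\in S$, and the cocycle
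$\gamma\mapsto\gamma s-s$ defines its class in $H^1(\Mod_g,V_\Z)$. Johnson's
computation of the abelianized Torelli group \cite{johnson} has the following
consequence.

\begin{thm}\label{thm-hain}
The group $H^1(\Mod_g,V)$ vanishes for $V\neq P_\Q$. For $V=P_\Q$ it is
one-dimensional and spanned by the class of $\nu_0$.
\end{thm}
\begin{proof}
See \cite[\S\S5, 6 and 8]{hain}.
\end{proof}

\begin{prop}\label{prop-inv}
The only $\Mod_g$-invariant element of $S$ is zero.
\end{prop}
\begin{proof}
The moduli space of curves with level three structure has a projective
compactification with boundary of codimension at least two, namely the Satake
compactification. A general complete intersection curve $Y$ misses this
boundary. By the Lefschetz theorem $\pi_1(Y)$ maps onto a subgroup of finite
index in $\Mod_g$, so $H^0(Y,V_\CC)=0$.

The horizontal sections on $Y$ form the group $\mathbb H^0$ of the quotient of
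the de Rham complex of $\cV$ by its subcomplex
$[F^0\to\Omega^1_Y\otimes F^{-1}]$. By Deligne's degeneration theorem
\cite[\S2]{zucker}, the hypercohomology of this subcomplex injects into
$H^*(Y,V_\CC)$. Thus every horizontal section on $Y$ comes from $H^0(Y,V_\CC)$
and vanishes. The curves $Y$ cover a dense subset.
\end{proof}

To describe the symbol of $\nabla$, let $N$ be a complex vector space of
dimension $g$ with dual $W$. The symplectic group of $W\oplus N$ contains
$\GL(N)$, and its Lie algebra contains the abelian subalgebra $\Sym^2N$ of
symmetric maps $W\to N$. Viewing $V_\CC$ as a representation of this group, we
write
\[
 V_\CC=\bigoplus_{d\text{ odd}}V^d,
\]
where a scalar $t\in\GL(N)$ acts on $V^d$ by $t^d$. We call $d$ the
\emph{degree}. Elements of $\Sym^2N$ raise the degree by two.

At a curve $C$ take $W=H^0(C,\omega_C)$. The fibre of $F^p/F^{p+1}$ is then
$V^{-2p-1}$. Dualizing the multiplication of forms gives a map from the tangent
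space $H^0(C,\omega_C^2)^*$ of $\cM_g$ to $\Sym^2N$, and $\nabla$ acts on the
graded pieces through this map. If $C$ is not hyperelliptic, the map is injective
by Max Noether's theorem. We denote its image by $T_C$. It is spanned by the
squares $v^2$ of the points $v$ of the canonical curve in $\PP(N)$. Here and
below, $\PP(N)$ is the space of lines in $N$, and we use the same letter for a
point and for a vector representing it.

\begin{defn}
A subspace $T\subseteq\Sym^2N$ is \emph{non-characteristic} for $V$ if no nonzero
vector of $V^1$ is killed by a hyperplane of $T$.
\end{defn}

\begin{prop}\label{prop-cont}
Suppose that $T_C$ is non-characteristic for all non-hyperelliptic curves $C$.
Then $S$ is finite-dimensional, and every germ of a horizontal section at a
non-hyperelliptic point of $\cT_g$ extends to an element of $S$.
\end{prop}
\begin{proof}
Split the Hodge filtration locally and write a section of $\cV/F^0$ as
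$s=(s_1,s_3,\dots)$ according to degree. By transversality, $s$ is horizontal if
and only if for all vector fields $\xi$ and all $d\ge3$
\begin{equation}\label{eq-system}
 \partial_\xi s_d+\xi\cdot s_{d-2}
 +\big(\text{terms of order zero in the } s_{d'},\ d'\ge d\big)=0 .
\end{equation}
Consider the coherent $\mathcal D$-module defined by this system, with the good
filtration in which the generators $s_d$ have level $(1-d)/2$. The symbols of the
equations at a covector $q$ are $q(\xi)s_d+\xi\cdot s_{d-2}$. Assume that they all
vanish and that $q\ne0$. Then $s_1$ is killed by $\ker q$, so $s_1=0$, and
inductively all $s_d$ vanish.

Over the non-hyperelliptic locus the characteristic variety is therefore
contained in the zero section. Hence the $\mathcal D$-module is a vector bundle
with flat connection there \cite[Prop.~2.2.5]{htt}, and its solutions form a
local system. The hyperelliptic locus has codimension $g-2\ge2$ in $\cT_g$. Its
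complement is simply connected, and sections extend across it by Hartogs'
theorem.
\end{proof}

\section{A Calculus for the Symbol}

In this section we verify the hypothesis of Proposition \ref{prop-cont} and its
analogue for certain graphs. There are two steps. We first show that a vector of
degree one which is killed by a hyperplane of $T$ is killed by $T$. Then we show
that it is killed by all of $\Sym^2N$. The facts from representation theory that
we use are collected in Appendix \ref{app}.

\subsection{Weights Along Subspaces}

\begin{defn}
Let $R$ be an algebraic representation of $\GL(N)$ and $U\subseteq N$ a subspace.
Choose a complement of $U$ and let $t\in\CC^*$ act by $t$ on $U$ and trivially on
the complement. We denote by $G^k_UR$ the sum of the weight spaces of weight at
least $k$. If $U=\CC v$ we write $G^k_vR$.
\end{defn}

Two complements differ by an element of $\Hom(N/U,U)$, which has weight one. So
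the filtration does not depend on the complement. In particular, let
$N=U_1\oplus\dots\oplus U_r$ and let $z\in G^{k_i}_{U_i}R$ for all $i$. Then every
weight $(w_1,\dots,w_r)$ of $(\CC^*)^r$ occurring in $z$ satisfies $w_i\ge k_i$.
If $z$ is nonzero of degree $d$, it follows that
\begin{equation}\label{eq-degree}
 d\ge k_1+\dots+k_r .
\end{equation}

\begin{lem}\label{lem-sl2}
Let $\xi\in\Sym^2N$ be nonzero, with image $U\subseteq N$. If $z\in\xi^kV_\CC$
and $\xi z=0$, then $z\in G^k_UV_\CC$.
\end{lem}
\begin{proof}
The tensor $\xi$ is a nondegenerate element of $\Sym^2U$. It is therefore the
raising operator of an $\mathfrak{sl}_2$-triple whose semisimple element generates
the above action of $\CC^*$. A highest weight vector in the image of $\xi^k$ has
weight at least $k$.
\end{proof}

\begin{lem}\label{lem-four}
Let $T\subseteq\Sym^2N$ contain the squares of a spanning set of vectors, and let
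$q\in T^*$. Suppose there are $\xi_1,\dots,\xi_4\in T$ with $q(\xi_i)\neq0$ such
that the sum of their images in $N$ is direct. Then every $a\in V^1$ killed by
$\ker q$ is killed by $T$.
\end{lem}
\begin{proof}
We may assume $a\ne0$ and $q(\xi_i)=1$. Let $k$ be maximal with
$z=\xi_1^ka\neq0$. The elements of $T$ commute and $\xi_i-\xi_1\in\ker q$. Hence
$Tz=0$ and $z=\xi_i^ka$ for all $i$. Complete $\bigoplus\im\xi_i$ to a
decomposition of $N$ by lines $\CC v$ with $v^2\in T$. By Lemma \ref{lem-sl2}, $z$
lies in $G^k$ for each of the four images and in $G^0$ for each of the lines. As
$z$ has degree $2k+1$, inequality \eqref{eq-degree} reads $2k+1\ge4k$. Thus $k=0$.
\end{proof}

\begin{rem}
Three subspaces would leave the possibility $k=1$. It occurs for $g=3$ and
$V=P_\Q$, in accordance with Nori's theorem.
\end{rem}

\subsection{Rigid Subsets}

In the following definition and in Lemma \ref{lem-ind} the dimension of $N$ is
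arbitrary.

\begin{defn}
A closed subset $\Sigma\subseteq\PP(N)$ which spans $N$ is \emph{rigid} if, for
every representation $R$ of $\GL(N)$ of degree one, the space
$\bigcap_{v\in\Sigma}G^0_vR$ lies in the isotypic component of the standard
representation $N$.
\end{defn}

\begin{ex}\label{ex-all}
The set $\PP(N)$ is rigid. Indeed, the intersection is then a subrepresentation
all of whose weights have nonnegative coordinates with sum one.
\end{ex}

\begin{prop}\label{prop-kernel}
Let $\dim N=g$, let $\Sigma\subseteq\PP(N)$ be rigid, and let $V\ne H_\Q$. If
$a\in V^1$ is killed by $v^2$ for all $v\in\Sigma$, then $a=0$.
\end{prop}
\begin{proof}
By Lemma \ref{lem-sl2} and rigidity, $a\in N\otimes I$ with
$I=\Hom_{\GL(N)}(N,V^1)$. Apply Schur's lemma and Lemma \ref{lem-pieri} to the
action $\Sym^2N\otimes N\otimes I\to V^3$. We obtain subspaces $I_1,I_2\subseteq I$
such that $\xi a=0$ if and only if $\xi\otimes a$ maps to zero in both
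$\Sym^3N\otimes I/I_1$ and $S_{2,1}N\otimes I/I_2$.

Take $\xi=v^2$ with $v\in\Sigma$. The first condition gives $a\in N\otimes I_1$.
The second says that $a$ lies in $v\otimes I$ modulo $N\otimes I_2$. Using two
distinct points $v$ we get $a\in N\otimes I_2$. Hence $a$ is killed by all of
$\Sym^2N$, and Lemma \ref{lem-top} gives $a=0$.
\end{proof}

Rigidity can be checked by induction on the dimension. For $v\in\Sigma$ let
$\Sigma/v\subseteq\PP(N/\CC v)$ be the closure of the projection of
$\Sigma\setminus\{v\}$.

\begin{lem}\label{lem-ind}
Let $Y$ be a connected projective nodal curve and $L$ a globally generated ample
line bundle on $Y$. Put $W=H^0(Y,L)$ and $N=W^*$, assume $r=\dim N\ge3$, and let
$\Sigma\subseteq\PP(N)$ be the image of $Y$. Suppose that
\begin{enumerate}[(i)]
 \item the map $W\otimes H^0(Y,\omega_Y)\to H^0(Y,L\otimes\omega_Y)$ is
 surjective, and
 \item $\Sigma/v$ is rigid for two distinct points $v\in\Sigma$.
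\end{enumerate}
Then $\Sigma$ is rigid.
\end{lem}
\begin{proof}
Let $R$ be irreducible of degree one, and let $a\neq0$ lie in $G^0_vR$ for all
$v\in\Sigma$. We have to show $R\simeq N$.

Extend the two points of (ii) to a basis of $N$ consisting of points of $\Sigma$.
By \eqref{eq-degree}, $a\notin G^1_vR$ for one of the two. The image of $a$ in the
representation $G^0_vR/G^1_vR$ of $\GL(N/\CC v)$ is then nonzero of degree one. It
lies in $G^0$ for the projection of each $v'\in\Sigma\setminus\{v\}$, as one sees
in a basis containing $v$ and $v'$. This condition is closed, so it holds on
$\Sigma/v$. By (ii) the restriction of $R$ to $\GL_{r-1}$ contains the standard
representation. Lemma \ref{lem-branch} now gives an embedding
\[
 R\subseteq\Sym^kW\otimes\Sym^kN\otimes N .
\]
We may assume $k\ge1$. Regard $a$ as a polynomial $a(v;w,w')$ on
$N\times W\times W$ of multidegree $(k,k,1)$.

Let $w\in W$ be general. Its divisor on $Y$ is reduced, and a section vanishing on
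this divisor is a multiple of $w$ because $Y$ is connected. Hence there is a basis
$v_1,\dots,v_r$ of points of $\Sigma$ whose dual basis $w_1,\dots,w_r$ begins with
$w_1=w$. The weights of $a$ in this basis have nonnegative coordinates with sum
one, so they are among the weights of the $v_i$. Consequently
$a(\,\cdot\,;w_1,w_j)$ is a linear combination of $w_1^k$ and $w_1^{k-1}w_j$. Since
$w$ was general, we conclude that
\[
 a(v;w,w')=w(v)^{k-1}A(v;w,w')
\]
with $A\in W\otimes N\otimes N$. Multiplication by $w(v)^{k-1}$ is injective and
equivariant, so $A$ also lies in $G^0_v$ for all $v\in\Sigma$. This means that
$A(v;w,w')=0$ whenever $v\in\Sigma$ and $w(v)=w'(v)=0$.

Let $Q$ be the cokernel of $L^{-1}\to N\otimes\cO_Y$. The last condition says that
$A$ is a section of the kernel $K$ of $N\otimes N\otimes L\to Q\otimes Q\otimes L$.
This kernel is an extension
\[
 0\to N\otimes\cO_Y\to K\to Q\to0 .
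\]
By Serre duality and (i), the map $H^1(L^{-1})\to N\otimes H^1(\cO_Y)$ is
injective. Thus $h^0(Q)\le r$ and $h^0(K)\le2r$. The tensors
$w(v)w'(n)+w'(v)w(n')$ with $n,n'\in N$ already give a space of sections of
dimension $2r$. So $A$ is one of them, and $a$ lies in the isotypic component
of $N$.
\end{proof}

\subsection{Smooth Curves}

\begin{prop}\label{prop-smooth}
If $C$ is not hyperelliptic, then $T_C$ is non-characteristic for every
$V\neq H_\Q$.
\end{prop}

For the proof we apply Lemma \ref{lem-ind} to successive projections of the
canonical curve.

\begin{lem}\label{lem-smooth}
Let $L$ be a globally generated line bundle on $C$ whose complete linear system
is birational onto its image $\Sigma$. Then $\Sigma$ is rigid.
\end{lem}
\begin{proof}
We use induction on $r=h^0(L)\ge3$. For $r=3$, condition (ii) of Lemma
\ref{lem-ind} holds by Example \ref{ex-all}. For $r\ge4$ and general $x\in C$, the
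bundle $L(-x)$ again satisfies the hypothesis, by the general position theorem
\cite[Ch.~III, \S1]{acgh}. So (ii) holds by induction.

Condition (i) goes back to Petri, and we recall an argument. Let $w\in W=H^0(L)$
be general, with divisor $Z$. A functional on $H^0(L\otimes\omega_C)$ which kills
$wH^0(\omega_C)$ has the form
$\eta\mapsto\sum_{z\in Z}f(z)\operatorname{Res}_z(\eta/w)$ for a function $f$ on
$Z$. Under the residue pairing, $W|_Z$ is the annihilator of $H^0(\omega_C)$ in
$H^0(L|_Z)$. If the functional kills all products, multiplication by $f$ therefore
preserves $W|_Z$. The points of $Z$ are eigenvectors of the transposed map. They
lie in a space of dimension $r-1$, any $r-1$ of them are independent, and there
are at least $r$ of them. Hence $f$ is constant, and the functional vanishes by
the residue theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-smooth}]
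A nonzero $q\in T_C^*$ is a quadratic differential. As $g\ge4$, the canonical
curve contains four independent points $v_i$ with $q(v_i^2)\ne0$. Now combine
Lemma \ref{lem-four}, Lemma \ref{lem-smooth} and Proposition \ref{prop-kernel}.
\end{proof}

\subsection{Explicit Calculations on Graphs}

Let $\Gamma$ be a trivalent $3$-edge-connected graph with set $E$ of edges, each
given an orientation. Let $Y_\Gamma$ be the stable curve with rational components
and dual graph $\Gamma$. These curves were studied by Bayer and Eisenbud
\cite{be}, and we recall what we need.

Taking residues identifies $W=H^0(Y_\Gamma,\omega)$ with the space
$H_1(\Gamma,\CC)$ of flows. Evaluation on an edge $e$ is a vector $v_e\in N$, and
no two of these vectors are proportional. The three vectors at a vertex $x$ span
a plane $N_x$, and their squares span $\Sym^2N_x$. The sheaf $\omega$ is globally
generated, and the canonical image of $Y_\Gamma$ is
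$\Sigma_\Gamma=\bigcup_x\PP(N_x)$.

Taking residues also identifies $H^0(Y_\Gamma,\omega^2)$ with $\CC^E$. By Menger's
theorem each edge is the only common edge of some pair of cycles. Hence the
multiplication map $W\otimes W\to\CC^E$ is surjective. Dually, the $v_e^2$ form a
basis of a subspace $T_\Gamma\subseteq\Sym^2N$, which contains $v^2$ for all
$v\in\Sigma_\Gamma$.

\begin{defn}
For $n\ge3$ the \emph{prism} $\Pi_n$ consists of two $n$-cycles whose
corresponding vertices are joined by $n$ edges, called rungs. We set
$\Gamma_4=K_{3,3}$ and $\Gamma_g=\Pi_{g-1}$ for $g\ge5$. The graph $\Gamma_g$ has
genus $g$.
\end{defn}

\begin{lem}\label{lem-graph}
The set $\Sigma_\Gamma$ is rigid for $\Gamma=K_4$, $K_{3,3}$ and $\Pi_n$.
\end{lem}
\begin{proof}
We have just checked condition (i) of Lemma \ref{lem-ind}. The projection
$\Sigma_\Gamma/v_e$ equals $\Sigma_{\Gamma'}$, where $\Gamma'$ arises from $\Gamma$
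by deleting $e$ and suppressing the two bivalent vertices. We use the following
deletions:
\[
\begin{array}{c|c|c}
 \Gamma & e & \Gamma'\\ \hline
 K_4 & \text{any edge} & \text{theta graph}\\
 K_{3,3} & \text{any edge} & K_4\\
 \Pi_3 & \text{any edge of a triangle} & K_4\\
 \Pi_n,\ n\ge4 & \text{any rung} & \Pi_{n-1}
\end{array}
\]
For the theta graph $\Sigma_{\Gamma'}$ is the whole projective line, which is
rigid. Each row offers at least two edges, so the claim follows by induction.
\end{proof}

\begin{prop}\label{prop-graph}
For $\Gamma=\Gamma_g$ the space $T_\Gamma$ is non-characteristic for every
$V\ne H_\Q$.
\end{prop}
\begin{proof}
Let $q\in T_\Gamma^*$ be nonzero. By Lemma \ref{lem-graph} and Proposition
\ref{prop-kernel} it suffices to find four elements as in Lemma \ref{lem-four}.

Let $g=4$. Flows on $K_{3,3}$ are $3\times3$ matrices whose rows and columns sum
to zero. Thus $N=\CC^2\otimes\CC^2$ and the edge vectors are $b_i\otimes c_j$,
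where $b_1+b_2+b_3=c_1+c_2+c_3=0$. The $b_i^2$ span $\Sym^2\CC^2$, and so do the
$c_j^2$. Hence $T_\Gamma$ is spanned by the squares of all points of the smooth
quadric $\{b\otimes c\}$. The squares of four general points of this quadric have
the required properties.

Let $g\ge5$. Choose an edge $e$ with $q(v_e^2)\neq0$, and call its ends $x$ and
$y$. There are vertex-disjoint cycles $c_x$ through $x$ and $c_y$ through $y$. If
$e$ is a rung, take the two $(g-1)$-cycles. Otherwise take the two squares between
consecutive rungs on either side of the square containing $e$. They are disjoint
because $g-1\ge4$.

The quadratic form $v\mapsto q(v^2)$ is nonzero on $N_x$ and on $N_y$. So the
three-dimensional space $N_x+N_y$ has a basis $u_1,u_2\in N_x$, $u_3\in N_y$ with
$q(u_i^2)\ne0$. Put $\xi_i=u_i^2$.

For the fourth element choose a minimal edge cut $D$ separating the vertices of
$c_x$ from those of $c_y$, and orient its edges from one side to the other. Then
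$e\in D$, $\#D\ge3$ and $\sum_{f\in D}v_f=0$. For a general flow $w$ put
\[
 \xi_4=\sum_{f\in D}\frac{v_f^2}{v_f(w)} .
\]
As a function of $w$, the value $q(\xi_4)$ has a pole along $v_e(w)=0$, so it is
nonzero for general $w$. Moreover $\xi_4w=\sum_{f\in D} v_f=0$, and clearly
$\xi_4c_x=\xi_4c_y=0$. By symmetry, $\im\xi_4$ annihilates $w$, $c_x$ and $c_y$.

Finally, $N_x+N_y$ is spanned by $v_e$, the vector of an edge of $c_x$ at $x$, and
the vector of an edge of $c_y$ at $y$. An element of this space annihilating $c_x$
and $c_y$ is a multiple of $v_e$, and $v_e(w)\neq0$. Therefore
$\im\xi_4\cap(N_x+N_y)=0$.
\end{proof}

\section{Degeneration}

We assume $V\ne H_\Q$ in this section. By Propositions \ref{prop-cont} and
\ref{prop-smooth}, $S$ is a finite-dimensional representation of $\Mod_g$. We now
use the graph $\Gamma=\Gamma_g$ to control the action of Dehn twists on it.

\subsection{Fourier Expansion at a Stable Curve}

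The versal deformation of $Y_\Gamma$ is parametrized by a polydisc with
coordinates $t_e$, $e\in E$, where $t_e=0$ is the locus on which the node $e$
persists. The monodromy around this locus is the Dehn twist $\tau_e$ along a
nonseparating curve. The $\tau_e$ commute.

\begin{prop}\label{prop-fourier}
Let $s\in S$ be a nonzero common eigenvector of the $\tau_e$ whose eigenvalues are
roots of unity. Then all these eigenvalues equal one.
\end{prop}
\begin{proof}
The bundle $\cV$ has a canonical extension to the polydisc, on which $\nabla$ has
logarithmic poles and to which $F$ extends by subbundles \cite{schmid}. For the
standard representation the fibre at the origin is $W\oplus N$. Here $W$ is the
limit Hodge subspace and $N=H^1(\Gamma,\CC)$ is the part of lowest weight. By the
Picard--Lefschetz formula the residue along $t_e=0$ is $cv_e^2$ at the origin,
with a constant $c\ne0$.

Choose a frame which splits $F$ and induces this decomposition at the origin. In
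the notation of \eqref{eq-system}, horizontality of $s$ implies the pointwise
estimate
\begin{equation}\label{eq-near}
 t_e\frac{\partial s_d}{\partial t_e}+c\,v_e^2\cdot s_{d-2}=O\big(|t|\,|s|\big)
 \qquad(e\in E,\ d\ge3).
\end{equation}

Assume that some eigenvalue differs from one. Then $s$ has a Laurent expansion
$s=\sum_\alpha s^\alpha t^\alpha$ in which $\alpha$ runs through a coset of $\Z^E$
in $\Q^E$ not containing $0$. In particular $|\alpha|$ is bounded away from zero.
For $x=(x_1,x_3,\dots)$ set
\[
 \sigma_\alpha(x)=\big(\alpha_ex_d+c\,v_e^2\cdot x_{d-2}\big)_{e\in E,\ d\ge3}.
\]
We claim that $|x|\le K|\sigma_\alpha(x)|$ with $K$ independent of $\alpha$. View
$\alpha$ as the functional $v_e^2\mapsto\alpha_e$ on $T_\Gamma$. For
$\xi=\sum\xi_ev_e^2\in\ker\alpha$ we have
$\sum_e\xi_e\sigma_\alpha(x)_{e,3}=c\,\xi\cdot x_1$. Proposition \ref{prop-graph}
and the compactness of the space of hyperplanes therefore give
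$|x_1|\le K_1|\sigma_\alpha(x)|$. For $d\ge3$ we have
$|\alpha|\,|x_d|\le|\sigma_\alpha(x)|+K_2|x_{d-2}|$, and the claim follows by
induction on $d$.

Integrate the square of \eqref{eq-near} over the torus on which all $|t_e|$ equal
$\varepsilon$. With $\rho_\alpha=\varepsilon^{2\sum_e\alpha_e}$, Parseval's
identity gives
\[
 \sum_\alpha|s^\alpha|^2\rho_\alpha
 \le K^2\sum_\alpha|\sigma_\alpha(s^\alpha)|^2\rho_\alpha
 \le K_3\,\varepsilon^2\sum_\alpha|s^\alpha|^2\rho_\alpha .
\]
For small $\varepsilon$ this forces $s=0$, a contradiction.
\end{proof}

\subsection{Classification of Normal Functions}

\begin{thm}\label{thm-nf}
Let $g\ge4$, let $B$ be a smooth connected variety with a dominant generically
finite morphism to $\cM_g$, and let $V\ne H_\Q$ be an irreducible representation
of odd weight. Then every normal function $\nu$ on $B$ with values in $\cJ(V)$
is torsion, unless $V=P_\Q$. In that case $k\nu=l\nu_0$ for some integers $k>0$
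and $l$.
\end{thm}
\begin{proof}
After shrinking $B$ we may assume that it is finite \'etale over a dense open
substack $U$ of the non-hyperelliptic locus. A local lift of $\nu$ extends to an
element $s\in S$ by Proposition \ref{prop-cont}. Since $\pi_1(U)\to\Mod_g$ is
surjective, the image $\Delta$ of $\pi_1(B)$ has finite index in $\Mod_g$. For
$\gamma\in\Delta$ we have $\gamma s-s\in V_\Z$.

The orbit of $s$ in $S/V_\CC$ is thus finite, and $\Mod_g$ acts on its span $S'$
through a finite group. The twists $\tau_e$ can be diagonalized simultaneously on
$S'$. Each character that occurs has finite order, and it has an eigenvector in
$S$ because $S$ is finite-dimensional. By Proposition \ref{prop-fourier} the
$\tau_e$ act trivially on $S'$. The conjugates of a nonseparating twist generate
$\Mod_g$, so $\gamma s-s\in V_\CC$ for \emph{all} $\gamma\in\Mod_g$.

Let $s_0\in S$ be a lift of $\nu_0$ if $V=P_\Q$, and put $s_0=0$ otherwise. By
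Theorem \ref{thm-hain} there are $\lambda\in\CC$ and $h\in V_\CC$ such that
$s-\lambda s_0-h$ is invariant. We take $\lambda=0$ if $s_0=0$. By Proposition
\ref{prop-inv},
\[
 s=\lambda s_0+h .
\]
The classes of $s$ and $s_0$ in $H^1(\Delta,V_\CC)$ are rational. For $V=P_\Q$
the second is nonzero, since restriction to a subgroup of finite index is
injective. Hence $\lambda\in\Q$. It follows that $\gamma h-h\in V$ for all
$\gamma\in\Delta$. As $\Delta$ has no nonzero invariants in
$V_\CC/V=V\otimes(\CC/\Q)$, the vector $h$ is rational too. Clearing denominators
proves the theorem.
\end{proof}

\section{Cycles on Products}

From now on $C$ is very general. Precisely, we require that its moduli point is
generic over $\overline\Q$, that its Mumford--Tate group is the full group of
symplectic similitudes, and that $\nu_0(C)$ has infinite order. This excludes a
countable union of proper analytic subsets.

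Every component of a Chow variety of $X=C^n\times J^m$ has points over the
algebraic closure of the function field $\overline\Q(\cM_g)$. Up to algebraic
equivalence, every cycle on $X$ is therefore a member of a family over a connected
finite \'etale Galois cover $B$ of a dense open $U\subseteq\cM_g$ containing $C$.
We call such a family a \emph{spread} of the cycle.

\subsection{Rational Coefficients}

\begin{thm}\label{thm-rat}
Let $C$ be a very general curve of genus $g\ge4$. Then the image of
\eqref{eq-aj}, tensored with $\Q$, equals
\[
 \big(\cJ(H)_\Q\otimes M_H\big)\ \oplus\ \big(\nu_0(C)\otimes M_P\big).
\]
The first summand is the image of the algebraically trivial cycles.
\end{thm}
\begin{proof}
Algebraically trivial cycles map to the intermediate Jacobian of a sub-Hodge
structure of type $\{(-1,0),(0,-1)\}$. Sub-Hodge structures are symplectic
subrepresentations, and $H_\Q$ is the only irreducible one of this type. So these
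cycles map to the first summand.

For an arbitrary homologically trivial cycle, decompose the normal function of a
spread according to \eqref{eq-dec} and apply Theorem \ref{thm-nf} to the
components. This shows that the image is contained in the displayed group.

Conversely, by the first fundamental theorem for the symplectic group, all
invariant classes on $J\times X$ are polynomials in divisor classes. Hence every
equivariant map from the cohomology of $J$ to that of $X$ is induced by an
algebraic correspondence. Applying these correspondences to zero-cycles of degree
zero and to the Ceresa cycle yields both summands.
\end{proof}

\subsection{Integral Coefficients}

\begin{thm}\label{thm-int}
Let $C$ be a very general curve of genus $g\ge4$. Then the image of
\eqref{eq-prim} is an infinite cyclic group. In particular $\nu_0(C)$ generates
a subgroup of finite index in it.
\end{thm}

The remaining difficulty is torsion. We exclude it by letting an elliptic factor
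degenerate, a device used for the integral Hodge conjecture by Benoist and Ottem
\cite{bo}. Recall that for an abelian variety $A$ the intermediate Jacobian of
one-cycles is the real torus $\Hom(H^3(A,\Z),\R/\Z)$. The class of a cycle is
obtained by integrating translation-invariant forms over a chain which it bounds.

On the Tate curve $E_q=\CC^*/q^\Z$ we consider the function
$y=\log|z|/\log|q|$ with values in $\R/\Z$. The form $dy$ represents a primitive
integral cohomology class.

\begin{lem}\label{lem-tate}
Let $A$ be an abelian variety and $\beta$ an invariant two-form on $A$ with
integral periods, whose integral over every algebraic curve vanishes. Let $Z_t$ be
an algebraic family of homologically trivial one-cycles on $A\times E_q$, where
$q=t^r$ and $t$ is a local coordinate at a point above the cusp on a finite cover
of a modular curve. Then $\AJ(Z_t)(\beta\wedge dy)$ tends to zero in $\R/\Z$ as
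$t\to0$.
\end{lem}
\begin{proof}
After a base change, the Tate curve has a regular model $\mathcal E$ whose special
fibre is a polygon with at least three sides. By semistable reduction we may
assume that $Z_t$ is a linear combination of the images of the fibres $D_t$ of
regular semistable families $\mathcal D$ which map to $A\times\mathcal E$ and whose
special fibres have smooth components $D_i$.

Each $D_i$ maps into one side of the polygon. Near $D_i$ the coordinate $z$
therefore lifts to a meromorphic function with divisor supported in the special
fibre. The corresponding real lift of $y$ is bounded, and away from the nodes it
converges locally uniformly to a constant $y_i$ as $t\to0$.

Cut $D_t$ along its vanishing circles. The images of these circles in $A$ shrink
to points. Their images in $A\times\R/\Z$ thus bound discs on which the lifts of
$y$ stay bounded and whose areas in $A$ tend to zero. Capping off both sides of
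each circle with the same disc, we write the image of $Z_t$ in $A\times\R/\Z$ as a
sum $\sum n_i\widehat D_i$ of closed surfaces, each of which is lifted to
$A\times\R$.

The lifted sum is homologous to zero, because $Z_t$ projects to zero in
$H_2(A,\Z)$. A chain which it bounds projects to a chain in $A\times\R/\Z$, and this
differs by an integral cycle from the image of a chain bounded by $Z_t$. By
Stokes' theorem,
\[
 \AJ(Z_t)(\beta\wedge dy)\equiv\sum_in_i\int_{\widehat D_i}y\,\beta \pmod\Z .
\]
The right hand side converges to $\sum n_iy_i\int_{D_i}\beta$. This is zero since
the $D_i$ are algebraic curves.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-int}]
Denote the image by $I$. It has rank one by Theorem \ref{thm-rat}.

We first show that $I$ is torsion-free. Let $x\in I$ be killed by an integer
$\ell\ge3$. Since $\nu_0(C)$ has infinite order, Theorem \ref{thm-nf} shows that
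the normal function of a corresponding spread is torsion. Enlarging $B$, we may
assume that it maps to the moduli space $\mathcal A_g(\ell)$ of principally
polarized abelian varieties with level structure. The normal function is then the
pull-back of the torsion section of $\cJ(P)$ over $\mathcal A_g(\ell)$ defined
by $x$.

The closure of the image of $B$ is the whole closed Jacobian locus, because the
moduli space of curves with symplectic level structure is connected. Taking the
closure of $B$ in suitable relative Chow varieties, we extend the spread over a
variety which maps properly onto this locus. By continuity its normal function is
still $x$.

Let $A$ be the Jacobian of a very general curve of genus $g-1$, and write
$\theta_A$ for the class of that curve. All curve classes on $A$ are multiples of
$\theta_A$. The products $A\times E$ with an elliptic curve $E$ lie in the closed
Jacobian locus, for every choice of level structure. Over a finite cover of the
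modular curve we thus obtain a family of cycles on $A\times E$ with constant class
$x$. If $\beta(\theta_A)=0$, then $\beta\wedge dy$ is a functional on $P$, and Lemma
\ref{lem-tate} shows that it vanishes on $x$.

Write $H=H_1\oplus\dots\oplus H_g$ as an orthogonal sum of hyperbolic planes, and
let $\theta_j^*$ be the positive generator of $\Lambda^2H_j^*$. We can choose the
level structure so that $E$ corresponds to any $H_i$ and $dy$ to any primitive
element of $H_i^*$. Hence $x$ is killed by all the forms
\[
 \eta_i\wedge\eta_j\wedge\eta_k
 \quad\text{and}\quad
 \eta_i\wedge(\theta_j^*-\theta_k^*),
 \qquad \eta_i\in H_i^*,\quad i,j,k\text{ distinct}.
\]
These generate $\Hom(P,\Z)$, so $x=0$.

It remains to show that $I$ is finitely generated. Let $\mu$ be the normal function
of a spread, with $k\mu=l\nu_0$. Its values at the points of $B$ above $C$ lie in
$I$ and have the same $k$-th multiple, so they coincide. The solutions of
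$k\mu=l\nu_0$ form a covering space of $\cM_g$, and $\pi_1(U)\to\Mod_g$ is
surjective. Therefore $\mu$ comes from a normal function on $\cM_g$, which is
determined by its value at $C$. Taking its class defines a homomorphism
$I\to H^1(\Mod_g,P)$. This is injective, since $I$ is torsion-free of rank one and
the class of $\nu_0$ has infinite order. The target is finitely generated, so
$I\simeq\Z$.
\end{proof}

\appendix
\section{Representations of the Classical Groups}\label{app}

We list the standard facts used in Section 3. A reference for them is \cite{gw}.

\begin{lem}\label{lem-pieri}
There is a decomposition $\Sym^2N\otimes N=\Sym^3N\oplus S_{2,1}N$ into two
non-isomorphic irreducible representations. For nonzero $v,n\in N$ the first
component of $v^2\otimes n$ is nonzero, and the second vanishes only if
$n\in\CC v$.
\end{lem}
\begin{proof}
This is Pieri's rule. Up to scalars the components are $v^2n\in\Sym^3N$ and
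$v\otimes(v\wedge n)\in N\otimes\Lambda^2N$.
\end{proof}

\begin{lem}\label{lem-top}
If an irreducible representation of $\Sp(W\oplus N)$ contains a nonzero vector of
degree one killed by $\Sym^2N$, then it is the standard representation.
\end{lem}
\begin{proof}
Let $\lambda_1\ge\dots\ge\lambda_g\ge0$ be the highest weight. The vectors killed
by $\Sym^2N$ form the irreducible representation of $\GL(N)$ with the same highest
weight. Its degree is $\sum\lambda_i$.
\end{proof}

\begin{lem}\label{lem-branch}
Let $r=\dim N\ge3$, and let $R$ be an irreducible representation of $\GL(N)$ of
degree one whose restriction to $\GL_{r-1}$ contains the standard representation.
Then $R$ embeds in $\Sym^kW\otimes\Sym^kN\otimes N$ for some $k\ge0$.
\end{lem}
\begin{proof}
By the branching rule, $(1,0,\dots,0)$ interlaces the highest weight of $R$. As the
entries of that weight sum to one, it is $(k+1,0,\dots,0,-k)$ or
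$(k,1,0,\dots,0,-k)$. By Pieri's rule both occur in the given tensor product.
\end{proof}

\end{document}
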